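\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\def\Re{{\rm Re\,}}
\def\Im{{\rm Im\,}}
\newcommand{\e}{\epsilon}
\newcommand{\lb}{\lambda}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\db}{\bar\partial}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Assumptions}[theorem]{Assumptions}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The KdV hierarchy: universality at every visible gradient catastrophe, and the sharp Sobolev exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the KdV hierarchy with small dispersion and real initial data of arbitrary shape. We prove Dubrovin's Painlev\'e asymptotics at every gradient catastrophe that satisfies explicit inequalities, which express that it has not been overtaken by oscillations. This covers the first catastrophe as well as later ones. For a generic catastrophe the data need only be in $H^{11/14}(\mathbb R)$ and $C^3$ near one point, and we show that the exponent $11/14$ is optimal. We also obtain higher order terms and treat non-generic catastrophes, in each case with the optimal Sobolev exponent.
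\end{abstract}

\section{Introduction}
The subject of this paper is the formation of dispersive shocks in the equations
\begin{equation}\label{KdVm}
u_t=(-1)^m\partial_x\mathcal L_m[u],\qquad u(x,0,\e)=u_0(x),\qquad m\in\mathbb N,
\end{equation}
of the KdV hierarchy. Here $\mathcal L_{-1}=\frac12$, and the differential polynomials $\mathcal L_j$, $j\ge0$, are given by
\[
\partial_x\mathcal L_j=(\e^2\partial_x^3+4u\partial_x+2u_x)\mathcal L_{j-1},\qquad \mathcal L_j[0]=0.
\]
The case $m=1$ is $u_t+6uu_x+\e^2u_{xxx}=0$. The flow on Schwartz functions extends continuously to $H^{-1}(\mathbb R)$ \cite{KKL}, and $u$ will always denote this solution. The uniform $H^s$ bounds of \cite{KT,KVZ} use only the conservation of the transmission coefficient, so they hold for all $m$. By interpolation, for fixed $x,t,\e$ the value $u(x,t,\e)$ is a continuous function of $u_0\in H^s$ if $s>\frac12$.

For $\e=0$ one obtains
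\[
u_t+a(u)u_x=0,\qquad a(u)=(-1)^{m+1}\frac{2^m(2m+1)!!}{m!}u^m.
\]
Let $u_0'(\xi)<0$, put $u_c=u_0(\xi)$, and let $f$ be the inverse of $u_0$ near $\xi$. The characteristics starting near $\xi$ are described by
\[
F(u;x,t):=-x+t\,a(u)+f(u)=0 .
\]
For odd $n\geq3$, we say that there is a gradient catastrophe of order $n$ at $(x_c,t_c)$ if
\begin{equation}\label{cat}
F=F'=\dots=F^{(n-1)}=0,\qquad k:=-F^{(n)}>0\qquad\text{at }(u_c;x_c,t_c),
\end{equation}
where primes are $u$-derivatives. The generic case is $n=3$. We allow both signs of $t_c$, so the case $u_0'(\xi)>0$ is included through the symmetry $(x,t)\mapsto(-x,-t)$.

Dubrovin \cite{Du} conjectured that near a generic catastrophe, $u-u_c$ is of order $\e^{2/7}$ and is described by the real pole-free solution $U(X,T)$ of the ${\rm P_I^2}$ equation
\begin{equation}\label{PI2}
X=TU-\Big[\tfrac16U^3+\tfrac1{24}(U_X^2+2UU_{XX})+\tfrac1{240}U_{XXXX}\Big],
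\end{equation}
later constructed in \cite{CV}. Claeys and Grava proved this for $m=1$ in \cite{CG1} and for all $m$ in \cite{CG2}. The second paper also gives a correction of order $\e^{4/7}$, with error $O(\e^{5/7})$. Claeys \cite{Cl} found the leading term for $m=1$ and $n>3$, in which $U$ is replaced by a pole-free solution of ${\rm P_I^{n-1}}$. In these three papers $u_0$ is negative, has a single hump, and is analytic in a strip and in two sectors, and only the first catastrophe is considered. Sobolev data were treated in \cite{MR} for times before the first catastrophe. For the analogous problem for the Benjamin-Ono equation see \cite{GGM}.

Our aim is to find out how much of these hypotheses is needed. We remove the conditions on sign, shape and analyticity, we allow other shocks to have formed earlier, and we determine the Sobolev regularity at which universality breaks down.

\subsection{Statement of results}
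Fix an odd $n\ge3$ and an integer $1\le J\le n$, which will be the number of terms in the expansion. Put
\begin{equation}\label{s}
s=\frac12+\frac{2J}{2n+1}.
\end{equation}

\begin{Assumptions}\label{ass}\
\begin{itemize}
\item[(a)] $u_0\in H^s(\mathbb R)$ is real.
\item[(b)] $u_0$ is of class $C^{n+J-1}$ near $\xi$, $u_0'(\xi)<0$, and \eqref{cat} holds.
\item[(c)] The catastrophe is {\em visible}: for every real $\lb\ne u_c$ there are $y^-<\xi<y^+$ such that $u_0\neq\lb$ on $[y^-,y^+]$ and
\begin{equation}\label{vis}
-\int_\xi^{y^+}G_\lb(u_0(y))dy<t_c\int_{u_c}^\lb G_\lb(v)a'(v)dv<\int_{y^-}^\xi G_\lb(u_0(y))dy .
\end{equation}
Here $G_\lb(v)=|v-\lb|^{1/2}$ if $\lb>u_c$, and $G_\lb(v)=|v-\lb|^{-1/2}$ if $\lb<u_c$.
\end{itemize}
\end{Assumptions}

The inequalities \eqref{vis} are a version, for general data, of the genus zero conditions in \cite{LL,DVZ}. Informally, the solitons ($\lb>u_c$) and wave trains ($\lb<u_c$) generated at level $\lb$ have not reached $x_c$ at time $t_c$.

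Define the scaling variables
\[
\delta=\Big(\frac{\e}{2^nk}\Big)^{\frac2{2n+1}},\quad
X=\frac{\delta^{1/2}}\e\big(x-x_c-a(u_c)(t-t_c)\big),\quad
T=\frac{2\delta^{3/2}}\e a'(u_c)(t-t_c),
\]
and the polynomials
\begin{align*}
&H_0(\zeta)=X-\frac T3\zeta+\frac{\zeta^n}{(2n+1)!!},\\
&H_i(\zeta)=-\frac{2^iF^{(n+i)}(u_c;x_c,t_c)}{k\,(2n+2i+1)!!}\zeta^{n+i}-\frac{2^ia^{(i+1)}(u_c)\,T}{a'(u_c)(2i+3)!!}\zeta^{i+1},\qquad 1\le i<J .
\end{align*}
Let $U(X,T)$ be the pole-free solution of ${\rm P_I^{n-1}}$ from \cite{CV,Cl}, normalized by \eqref{U} below. For $n=3$ it is the solution of \eqref{PI2} mentioned above. Let $D_l$ be the derivation of differential polynomials in $V$ given by the KdV flow $D_lV=4^{-l}\partial_X\mathcal L_l[V]$, with $\e=1$. Let $\mathcal D_i$ be obtained from $H_i$ by replacing $\zeta^l$ with $D_l$. The factor $T$ in $\mathcal D_i$ is treated as a constant. Define $V_0,\dots,V_{J-1}$ by
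\begin{equation}\label{Vi}
\sum_{i}\delta^iV_i=\exp\Big(\sum_{i\ge1}\delta^i\mathcal D_i\Big)V\pmod{\delta^J},\qquad\text{evaluated at }V=2U .
\end{equation}
Thus $V_0=2U$, $V_1=\mathcal D_1V$ and $V_2=(\mathcal D_2+\frac12\mathcal D_1^2)V$.

\begin{theorem}\label{thm1}
Let $m\in\mathbb N$ and let Assumptions \ref{ass} hold. As $\e\to0$, uniformly for $(X,T)$ in compact sets,
\begin{equation}\label{main}
u(x,t,\e)=u_c+\sum_{i=0}^{J-1}\delta^{i+1}V_i(X,T)+o(\delta^J).
\end{equation}
In particular, at a visible generic catastrophe,
\[
u(x,t,\e)=u_c+\frac{2\e^{2/7}}{(8k)^{2/7}}U(X,T)+o(\e^{2/7})
\]
for every $u_0\in H^{11/14}(\mathbb R)$ which is $C^3$ near $\xi$.
\end{theorem}

\begin{remark}\label{first}
The first catastrophe is always visible. Indeed, let $u_0\in C^1$ satisfy (a) and (b), and let $y\mapsto y+t_ca(u_0(y))$ be nondecreasing. For $y^-<\xi$ in the component of $\{u_0\ne\lb\}$ containing $\xi$,
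\[
\int_{y^-}^\xi G_\lb(u_0)dy-t_c\int_{u_c}^{u_0(y^-)}G_\lb a'\,dv=\int_{y^-}^\xi G_\lb(u_0)\,d\big(y+t_ca(u_0)\big).
\]
This is positive, and it grows as $y^-$ moves to the left end of the component. In that limit either $u_0(y^-)\to\lb$ or the first integral diverges. This gives the second inequality in \eqref{vis}, and the first is symmetric.

Theorem \ref{thm1} with $n=J=3$ therefore applies to the data of \cite{CG2}. For them it reduces the error after two terms from $O(\e^{5/7})$ to $O(\e^{6/7})$, and it gives the third term.
\end{remark}

\begin{remark}\label{later}
For large $|\lb|$, \eqref{vis} holds because $u_0$ is bounded. For $\lb$ near $u_c$ it follows from (b). Indeed, on the side of $\xi$ where $u_0$ takes the value $\lb$ one uses the identity above, and on the other side one uses that the middle term of \eqref{vis} tends to $0$. Finitely many intervals $[y^-,y^+]$ serve for the remaining $\lb$.

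Visibility is therefore preserved by uniformly small perturbations that vanish near $\xi$. It is also preserved by perturbations of any given size that are supported far enough away. Adding a distant steep hump gives examples in which the visible catastrophe occurs long after the first one.
\end{remark}

The smoothness in (b) is what is needed to define $V_{J-1}$. Our second result says that (a) cannot be weakened in the Sobolev scale.

\begin{theorem}\label{thm2}
Let $u_0\in C_c^\infty(\mathbb R)$ satisfy Assumptions \ref{ass} with $t_c>0$. Let $\mathcal I$ be a compact interval with $\xi$ in its interior, let $\frac12<s'<s$, and let $\mathcal X$ be the closure of the real functions of $C_c^\infty(\mathbb R\setminus\mathcal I)$ in $H^{s'}$. For all $W$ in a small ball around $0$ in $\mathcal X$, the data $u_0+W$ satisfy (b) and (c). For a dense $G_\delta$ set of $W$ in this ball, the solution with these data satisfies
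\[
\limsup_{\e\to0}\ \delta^{-J}\Big|u(x_c,t_c,\e)-u_c-\sum_{i=0}^{J-1}\delta^{i+1}V_i(0,0)\Big|=\infty .
\]
\end{theorem}

For a generic catastrophe, the exponents $\frac{11}{14}$, $\frac{15}{14}$, $\frac{19}{14}$ are thus optimal for one, two and three terms. We do not prove that visibility is necessary, and we make no claim about catastrophes inside an oscillatory zone.

\medskip

The proofs use a Riemann-Hilbert (RH) problem formulated with the Weyl functions of $u_0$ at $\xi$. Weyl functions were used to solve KdV in \cite{Ry}. At distance $\eta\gg\e$ from the real axis, \eqref{vis} allows us to replace them by the Weyl functions of a finite interval, so no information on the global spectrum is needed. The resulting jumps are close to those of the model problem only in $L^2$, as in the sum rule arguments of \cite{DK}, and small norm theory does not apply. We use instead an a priori bound that comes from the positivity of the spectral density. The model problem is that of \cite{CV,Cl}, and the non-analytic phase is handled by a $\db$-extension in the manner of \cite{MM}. The counterexample is a focusing wave packet, the mechanism behind dispersive blow-up \cite{BS}.

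\section{Riemann-Hilbert problem for the KdV hierarchy}
We translate so that $\xi=0$, and we write
\[
q=u_0-u_c,\qquad z=\lb-u_c=\sigma+i\tau .
\]
All roots are principal, and $\sigma_1,\sigma_3$ are Pauli matrices. Approximate $u_0$ by Schwartz functions that converge in $H^s$ and in $C^{n+J-1}$ near $0$, and that have the same Taylor polynomial of degree $n+J-1$ at $0$. By continuity of the flow, it suffices to prove \eqref{main} uniformly along the tail of this sequence. So we assume that $u_0$ is Schwartz. All constants $C,c>0$ and all $o(\cdot)$ terms will be uniform along the sequence and for bounded $(X,T)$.

Equation \eqref{KdVm} is the compatibility condition of
\begin{equation}\label{Lax}
\e^2\psi_{xx}+u\psi=\lb\psi,\quad \psi_t=\mathcal P\psi_x-\tfrac12\mathcal P_x\psi,\quad
\mathcal P=2(-1)^m\sum_{j=0}^m(4\lb)^{m-j}\mathcal L_{j-1}.
\end{equation}
Hence every solution $\psi(y)$ of
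\begin{equation}\label{Schr}
\e^2\psi''=(z-q)\psi
\end{equation}
extends to a solution of \eqref{Lax}. Its value at $(x,t)$ is
\[
\psi[x,t]=E(z)\big(\psi(0),\e\psi'(0)\big)^T .
\]
The row vector $E$ is entire, real for real $z$, and of order at most $m+1$.

The Jost solutions $f_\pm$ of \eqref{Lax} behave like $\exp\big(\mp\sqrt\lb\,(x+(-4\lb)^mt)/\e\big)$ as $x\to\pm\infty$. Let $m_\pm=\e f_\pm'(0)/f_\pm(0)$ be the Weyl functions at time $0$. Put
\[
\theta(z)=\frac12\int_0^z\frac{x-t\,a(u_c+v)}{\sqrt{z-v}}dv=\sqrt\lb\,\big(x+(-4\lb)^mt\big)+O(\lb^{-1/2}),\qquad z\to\infty .
\]
This is $z^{1/2}$ times a real polynomial. Define the row vector
\[
Y=z^{-1/4}\Big(\frac{f_+[x,t]}{f_+(0)},\frac{f_-[x,t]}{f_-(0)}\Big)e^{\theta\sigma_3/\e}.
\]

\subsubsection*{RH problem for $Y$}
\begin{itemize}
\item[(a)] $Y$ is analytic in $\mathbb C\setminus(-\infty,\sup q]$, and $Y(\bar z)=\overline{Y(z)}$.
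\item[(b)] $z^{1/4}Ye^{-\theta\sigma_3/\e}=E\mat11{m_+}{m_-}$ with $E$ entire. This takes the place of the jump and pole conditions.
\item[(c)] $z^{1/4}Y\to(1,1)$ uniformly as $z\to\infty$, and
\begin{equation}\label{rec}
z^{1/2}Y_1Y_2=1+\frac{u(x,t,\e)-u_c}{2z}+o(z^{-1}),\qquad z\to i\infty .
\end{equation}
\end{itemize}
Property (c) is the usual large $\lb$ behavior of the Jost solutions and of their product.

We need two facts from Weyl's theory \cite[Ch.~9]{CL}. Let $\tau>0$. Since $(\Im\e\psi'\bar\psi)'=\tau|\psi|^2/\e$, we have
\[
\mp\Im m_\pm=\frac\tau\e\Big|\int_0^{\pm\infty}|f_\pm/f_\pm(0)|^2dy\Big|\ge c\tau(1+|z|)^{-3/2}(1+|m_\pm|^2).
\]
So the matrix in (b) has a polynomially bounded inverse on $|\tau|=1$. The maximum principle for $E(z)\exp(-z^{2m+2}/\e)$ in the strip $|\tau|\le1$ then gives
\begin{equation}\label{crudeE}
|E|\le e^{C/\e}\sup_{|\tau|=1}|Y|\qquad\text{on bounded subsets of the strip.}
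\end{equation}

Call $\psi$ admissible at $y\ne0$ if $y\,\Im(\psi'\bar\psi)(y)\le0$. It is then admissible between $0$ and $y$ as well, and $f_\pm$ is admissible for all $\pm y>0$. For the solutions admissible at $y$, the values $\e\psi'(0)/\psi(0)$ fill a disc of diameter $\e/(\tau|\int_0^y|\psi_D|^2|)$, where $\psi_D(0)=0$ and $\e\psi_D'(0)=1$. The Wronskian with any solution $\psi$ bounds the Cauchy data of $\psi_D$ at $y$ from below. Hence, for bounded $z$ and $|y|\ge\e$,
\begin{equation}\label{disc}
\text{diameter}\le \frac C\tau\,\frac{|\psi(y)|^2+|\e\psi'(y)|^2}{|\psi(0)|^2}.
\end{equation}

\section{Asymptotic analysis of the RH problem as $\e\to0$}
We use the two scales
\[
d=\e^{s-1/2}\asymp\delta^J,\qquad \eta=d^{1+\frac1{2n+1}} .
\]
Then $d^2\ll\eta\ll d\le C\delta$. Since $J\le n$, the ratio $\e/\eta$ is a positive power of $\e$. In Sections \ref{phases}--\ref{origin} we take $\tau\ge0$, and we extend all functions to $\tau<0$ by reflection.

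\subsection{The phase functions}\label{phases}
Choose $y_0>0$ so small that on $[-y_0,y_0]$ the data are $C^{n+J-1}$, with $u_0'<0$, $t_ca'(u_0)>0$ and $F^{(n)}(u_0;x_c,t_c)<0$. Then $y+t_ca(u_0(y))$ increases on this interval. Next choose a small $r>0$ with $|q(\pm y_0)|>8r$, and take $Z\ge4\sup|q|+4$.

We cover the $\sigma$-axis by the following open intervals $I_j$, each with its points $y^\pm$:
\begin{itemize}
\item $I_0=(-3r,3r)$, with $y^\pm=\pm y_0$;
\item $I_{+\infty}=(Z,\infty)$ and $I_{-\infty}=(-\infty,-Z)$, with $y^\pm=\pm\infty$;
\item finitely many bounded intervals in $\{|\sigma|>r\}$, on the closure of each of which Assumption \ref{ass}(c) holds with fixed $y^\pm$.
\end{itemize}
For $j\ne0$ we call $I_j$ a band if it lies in $\sigma<0$, and a gap otherwise. Put $\cU_j=\{\sigma\in I_j,\ |\tau|\le2\eta\}$ for $j\ne0$, and $\cU_0=\{|\sigma|,|\tau|<3r\}$. With $p_*=\sqrt{z-q(y)}$, define
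\[
\vartheta_+=\int_0^{y^+}p_*dy-\theta,\qquad \vartheta_-=\int_{y^-}^0p_*dy+\theta .
\]

\begin{lemma}\label{lemphase}
If $I_j$ is bounded, then $\Re\vartheta_\pm\ge c\tau$ for $z\in\cU_j$ with $|z|\ge r/2$.
\end{lemma}
\begin{proof}
First let $(x,t)=(x_c,t_c)$, so that $\theta=-t_c\int_0^za'(u_c+v)\sqrt{z-v}\,dv$. On a gap, \eqref{vis} says that $\vartheta_\pm>0$. On a band, $\Re\vartheta_\pm=0$ and \eqref{vis} says that $\partial_\tau\Re\vartheta_\pm>0$. For $j=0$ and small $r$ we have $\Re\vartheta_+\ge c$, and
\[
\vartheta_-=\int_{-y_0}^0p_*\,d\big(y+t_ca(u_0)\big)-t_c\int_{q(-y_0)}^za'(u_c+v)\sqrt{z-v}\,dv .
\]
The first term has real part $\ge0$, and $\ge c$ if $\sigma\ge r/4$. The second term is imaginary for $\tau=0$, and its real part has a positive $\tau$-derivative there.

In all cases $\Re\vartheta_\pm\ge c\,\Re z^{1/2}$. Moving $(x,t)$ adds to $\theta$ the product of $z^{1/2}$ and a real polynomial with $o(1)$ coefficients. The real part of this product is $o(\Re z^{1/2})$.
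\end{proof}

\subsection{First transformation $Y\mapsto Y^{(j)}$}
Split $q=q_1+q_2$ on $[y^-,y^+]$, put $p=\sqrt{z-q_1}$, and write solutions of \eqref{Schr} as
\[
\psi=p^{-1/2}(\alpha+\beta),\qquad \e(p^{1/2}\psi)'=p(\alpha-\beta).
\]
Then
\begin{equation}\label{Dirac}
\begin{aligned}
&\alpha'=\Lambda\alpha+w\beta,\qquad \beta'=-\Lambda\beta-w\alpha,\\
&\Lambda=\frac p\e+w,\qquad w=-\frac{q_2}{2\e p}-\frac\e2p^{-1/2}(p^{-1/2})'' .
\end{aligned}
\end{equation}
The Wronskian is $\cW(\psi,\tilde\psi):=\frac\e2(\psi\tilde\psi'-\psi'\tilde\psi)=\beta\tilde\alpha-\alpha\tilde\beta$.

For $j=0$ we take $q_1=q$. For $j\ne0$, $q_1$ is the convolution of $q$ with an even, compactly supported mollifier of width $\ell=\e/K$. Here $K=1$ if $I_j$ is bounded. The band $I_{-\infty}$ is divided into blocks $[-4K^2,-K^2]$ with $K=2^l\sqrt Z$, $l\geq0$.

Let $A=\alpha\exp(-\frac1\e\int_0^yp_*)$ and $B=\beta\exp(\frac1\e\int_0^yp_*)$. Define $\psi_+$ by $(A,B)=(0,1)$ at $y^+$, and $\psi_-$ by $(A,B)=(1,0)$ at $y^-$. For $j=-\infty$ we mean the multiples of $f_\pm$ with this normalization at $\pm\infty$, which do not depend on $K$. At $y=0$ we write $(\alpha,\beta)=(\varrho_+,1)/\ft_+$ for $\psi_+$ and $(\alpha,\beta)=(1,\varrho_-)/\ft_-$ for $\psi_-$. Then
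\begin{equation}\label{W}
\cW:=\cW(\psi_+,\psi_-)=\frac{1-\varrho_+\varrho_-}{\ft_+\ft_-},\qquad
z^{1/4}\psi_\pm(0)=\frac{1+\varrho_\pm}{\ft_\pm}\big(1+O(\e^2K^{-4})\big),
\end{equation}
the second formula for $|z|\ge r/2$. We put $\ft=1/\cW$ and $Y^{(+\infty)}=Y$, and otherwise
\[
Y^{(j)}=(\psi_+[x,t],\psi_-[x,t])\,e^{\theta\sigma_3/\e}\times
\begin{cases}\ft&\text{if $I_j$ is a band,}\\ 1&\text{if not.}\end{cases}
\]

When $q_1=q$, Gronwall's inequality and $\Re p\ge0$ give
\begin{equation}\label{Gron}
|\varrho_\pm|+|\ft_\pm-1|\le C\Big|\int_0^{y^\pm}|w|dy\Big|\qquad\text{if the integral is small.}
\end{equation}
At finite $y^\pm$ we have $\e\psi_\pm'/\psi_\pm=\mp p+\e q_1'/(4p^2)$ with $\e q_1'=o(1)$. So $\psi_\pm$ is admissible there.

Now let $z$ be bounded, $|z|\ge r/2$ and $\tau\ge\eta$. Apply \eqref{Gron} and \eqref{disc} on a fixed small interval around $0$ where $|q|\le r/4$. There $w=O(\e)$, and the Weyl discs have diameter $O(\tau^{-1}e^{-c\tau/\e})$. They contain the values belonging to both $f_\pm$ and $\psi_\pm$, so
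\begin{equation}\label{mloc}
m_\pm=\mp z^{1/2}+O(\e),\qquad \varrho_\pm=O(\e).
\end{equation}

Suppose also that $I_j$ is bounded, $z\in\cU_j$, and $|\psi_\pm(0)|\asymp1$. Write
\[
\frac{\psi_\pm}{\psi_\pm(0)}=(1-b_\pm)\frac{f_\pm}{f_\pm(0)}+b_\pm\frac{f_\mp}{f_\mp(0)} .
\]
By \eqref{mloc}, $b_\pm=O(\e)$. By \eqref{disc} at $y^\pm$, $|b_\pm e^{\pm2\theta/\e}|\le C\tau^{-1}e^{-2\Re\vartheta_\pm/\e}$. Lemma \ref{lemphase} gives
\begin{equation}\label{match}
(\psi_+[x,t],\psi_-[x,t])e^{\theta\sigma_3/\e}=Y\,(I+O(\e))\,{\rm diag}\big(z^{1/4}\psi_+(0),z^{1/4}\psi_-(0)\big).
\end{equation}
For $j=-\infty$ this holds without the error term.

\subsection{Bands and gaps}
\begin{lemma}\label{lemband}
There is a function $e\ge0$ on $\bigcup_{j\ne0}\cU_j$ whose $L^1$ and $L^2$ norms on horizontal lines are uniformly $o(d)$, which is uniformly $o(1)$ for $|\tau|\ge\eta$, and for which the following holds when $j\ne0$.
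\begin{itemize}
\item[(i)] $Y^{(j)}=Y(I+O(e))$ for $|\tau|\ge\eta$.
\item[(ii)] $Y^{(j)}$ is analytic in $\cU_j$ if $I_j$ is a gap, and in $\cU_j\setminus\mathbb R$ if it is a band.
\item[(iii)] On a band, $Y^{(j)}_+=-iY^{(j)}_-S$ with $S$ unitary and $S=\sigma_1+O(e)$. Moreover
\begin{equation}\label{pos}
|Y_+^{(j)}|^2=-2\,\Im\big(Y^{(j)}_1Y^{(j)}_2/\ft\big)_+ .
\end{equation}
\item[(iv)] On bounded parts of a band, the Cauchy data of $\ft\psi_\pm$ at $0$ are $O(\tau^{-1/2})$.
\end{itemize}
\end{lemma}
\begin{proof}
{\em Step 1: size of $w$.} We have $|p|\asymp K$ and
\[
|w|\le C\mathsf w,\qquad \mathsf w=\frac{|q_2|+\ell^2|q_1''|+\ell^2|q_1'|^2}{\e K}.
\]
Since $\frac12<s<\frac32$, the Fourier transform gives
\begin{align*}
&\|q_2\|_2+\ell^2\|q_1''\|_2=o(\ell^s),\qquad \|q_1'\|_2\le C(1+\ell^{s-1}),\\
&\|q_2\|_\infty+\ell\|q_1'\|_\infty+\ell^2\|q_1''\|_\infty=o(\ell^{s-1/2}).
\end{align*}
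Also $\|q_1'\|_4^2\le C\|q_1''\|_2$. Hence $\|\mathsf w\|_\infty=o(1/(\e K))$ and
\[
\e K\|\mathsf w\|_2^2\le e_K^2,\qquad e_K=o(1)\,d\,K^{-s-1/2}.
\]
The factor $o(1)$ is independent of $K$, and we take it to decay so slowly that $e_1\ge\e$. Expanding $p_*$ around $p$ and integrating by parts, we find that the integral of $\Lambda-p_*/\e$ over any subinterval is at most
\begin{equation}\label{norm}
C\Big(\frac{\|q_2\|_2^2}{\e K^3}+\frac{\e|q_1'|_{\rm endpoints}}{K^3}+\frac{\e\|q_1'\|_2^2}{K^5}\Big)\le\frac{Ce_K}K .
\end{equation}

{\em Step 2: away from the spectrum.} Consider $\psi_+$; the case of $\psi_-$ is symmetric. Let $(\hat\alpha,\hat\beta)$ be $(\alpha,\beta)e^{\int_0^y\Lambda}$, rescaled so that $\hat\beta(y^+)=1$. Put $\hat\ft=1/\hat\beta$ and $\varrho=\alpha/\beta$. By \eqref{norm}, $\hat\ft(0)$ and $\hat\ft(y^-)$ equal $\ft_+$ and $\ft$ up to factors $1+O(e_K/K)$. We have
\[
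\hat\beta(y)=1+\int_y^{y^+}w\hat\alpha,\qquad \hat\alpha(y)=-\int_y^{y^+}e^{-2\int_y^{y'}\Lambda}\,w\hat\beta\,dy' .
\]
Suppose that $\Re\Lambda\ge cK/\e$. Young's inequality gives
\[
\|\hat\alpha\|_2\le C\frac\e K\|w\|_2\|\hat\beta\|_\infty,\qquad
\|\hat\alpha\|_\infty\le C\Big(\frac\e K\Big)^{1/2}\|w\|_2\|\hat\beta\|_\infty .
\]
It follows that
\begin{equation}\label{Volt}
|\hat\ft-1|+|\varrho|^2\le Ce_K^2/K^2 .
\end{equation}
This applies throughout $\cU_j$ for a bounded gap, where $p$, $p_*$ and $\theta$ are analytic. By \eqref{W} and \eqref{match}, the lemma holds there with $e=e_1$. For $j=+\infty$ it holds with $e=0$.

{\em Step 3: bands.} We work in $\mathcal Q=[-8K^2,-K^2/2]\times[0,K^2]$. For a bounded band, $\mathcal Q$ is a fixed rectangle over an interval slightly larger than $I_j$. At the center of $\mathcal Q$, \eqref{Volt} holds.

For $\tau=0$, both $p$ and $w$ are imaginary. Hence $|\Re w|\le C\tau K^{-2}\mathsf w$ and $\gamma:=\Re\Lambda\ge c\tau/(\e K)$, so that $|\Re w|\le\gamma/2$. The flux $D=|\beta|^2-|\alpha|^2$ is constant for $\tau=0$. For $\tau>0$, as long as $D>0$, we use $|\beta|\le|\alpha|+\sqrt D$ to get
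\[
D'=-2\gamma D-4\gamma|\alpha|^2-4\,\Re w\,\Re(\alpha\bar\beta)\le-2\gamma D+\frac{2(\Re w)^2}\gamma D .
\]
Since $\int(\Re w)^2/\gamma\le Ce_K^2/K^2$, integration from $y^+$ shows that $D$ stays positive and that
\begin{equation}\label{flux}
1-|\varrho|^2\ge|\hat\ft|^2\exp(-Ce_K^2/K^2).
\end{equation}
In particular $\varrho$ and $\hat\ft$ are analytic in $\mathcal Q$, and
\begin{equation}\label{harm}
|\varrho|^2+|1-\hat\ft|^2\le\mathfrak h:=2\,\Re(1-\hat\ft)+Ce_K^2/K^2 .
\end{equation}
The function $\mathfrak h$ is positive and harmonic in $\mathcal Q$, and it is $O(e_K^2/K^2)$ at the center. By its Poisson representation, for $0\le\tau\le2\eta$ we have $\mathfrak h\le Ce_K^2/\tau$ over the block, and $\int_{\rm block}\mathfrak h\,d\sigma\le Ce_K^2$.

Let $e$ be $e_K/K$ plus the sum of the three functions $\sqrt{\mathfrak h}$ that belong to $\ft_+$, $\ft_-$ and $\ft$. On the block,
\begin{equation}\label{eblock}
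\|e\|_{L^2}\le Ce_K,\qquad \|e\|_{L^1}\le CKe_K,\qquad e\le Ce_K\tau^{-1/2}.
\end{equation}
As $s>\frac12$ and $d^2\ll\eta$, summation over $K$ gives the stated properties of $e$. Now (i) follows from \eqref{W} and \eqref{match}, and (ii) is clear.

For (iv), note that $\ft\psi_+$ has $(\alpha,\beta)=(\varrho_+,1)\,\ft_-/(1-\varrho_+\varrho_-)$ at $0$. By \eqref{flux}, $|\ft_-|^2\le C|1-\varrho_+\varrho_-|$. By Harnack's inequality, $\Re(1-\varrho_+\varrho_-)\ge c\tau$. The same argument applies to $\ft\psi_-$.

{\em Step 4: the jump.} Let $\tau=0$ and $\mathsf f_\pm=\ft\psi_\pm$. Flux conservation makes the map $(B(y^-),A(y^+))\mapsto(A(y^-),B(y^+))$ unitary. It sends $(1,0)$ to $(\fr_+,\ft)$ and $(0,1)$ to $(\ft,\fr_-)$, these being the values for $\mathsf f_+$ and $\mathsf f_-$. This defines $\fr_\pm$. The solution $-i\bar\psi$ has amplitudes $(\bar B,\bar A)$. Comparing the values of $(A(y^-),B(y^+))$, we get
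\[
\mathsf f_+=-i(\fr_+\bar{\mathsf f}_++\ft\bar{\mathsf f}_-),\qquad \mathsf f_-=-i(\ft\bar{\mathsf f}_++\fr_-\bar{\mathsf f}_-).
\]
These relations persist at $(x,t)$, because $E$ is real. Thus
\begin{equation}\label{S}
S=\mat{\fr_+e^{2\theta_+/\e}}{\ft}{\ft}{\fr_-e^{-2\theta_+/\e}},\qquad \fr_-/\ft=-\overline{\fr_+/\ft}.
\end{equation}
Since $|\fr_\pm|=|\varrho(y^-)|$, \eqref{harm} gives $S=\sigma_1+O(e)$. Finally, multiply the two relations by $\mathsf f_-/\ft$ and $\mathsf f_+/\ft$ and add them. The cross terms have a real sum, and \eqref{pos} follows.
\end{proof}

\subsection{The neighborhood of the origin}\label{origin}
For $z\in I_0$ let $y_z=f(u_c+z)$ be the turning point. Define the boundary values
\[
\phi_\pm=\theta_\pm+\int_{y_z}^0p_{*,\pm}\,dy=-\frac{z_\pm^{1/2}}2\int_0^1\frac{F(u_c+vz;x,t)}{\sqrt{1-v}}dv,
\]
and the matrix
\[
v_\phi=e^{-\phi_-\sigma_3/\e}\mat1{-i}01e^{\phi_+\sigma_3/\e}.
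\]
For small $r$, \eqref{cat} gives $\Re\phi_\pm\ge-C\e$. So $v_\phi$ and its inverse are bounded.

\begin{lemma}\label{lemcrit}
$Y^{(0)}$ is analytic in $\cU_0\setminus\mathbb R$ and continuous up to $I_0$ from both sides, with $Y^{(0)}_+=Y^{(0)}_-(v_\phi+O(\e))$. For $|\tau|\ge\eta$ and $|z|\ge r/2$ we have $Y^{(0)}=Y(I+O(\e))$.
\end{lemma}
\begin{proof}
Let $z$ be real with $|z|\le7r$. Since $q\in C^3$ and $q'<0$, Olver's theorem on a simple turning point \cite[Ch.~11, Theorem 3.1]{Ol} applies uniformly in $z$. It provides two solutions on $[-y_0,y_0]$ which, together with their derivatives, are given by the Liouville transforms of ${\rm Ai}$ and ${\rm Bi}$ with errors $O(\e)$ relative to their envelopes.

Put $\hat\psi_\pm=\psi_\pm\exp(\mp\frac1\e\int_{y_z}^0p_*)$. Then $\hat\psi_+$ is real. To relative accuracy $O(\e)$, it has at $y_0$ the Cauchy data of the transform of $2\sqrt\pi{\rm Ai}$. In the same sense, $\hat\psi_-$ has at $-y_0$ the data of the transform of $\sqrt\pi({\rm Bi}-i{\rm Ai})$. Therefore $\cW=1+O(\e)$.

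The data at $-y_0$ also give $\cW(\overline{\hat\psi_-},\hat\psi_-)=i$. Hence $\hat\psi_-=(-i\hat\psi_++\cW\,\overline{\hat\psi_-})/\overline{\cW}$. Since $Y^{(0)}_+=(\hat\psi_+,\hat\psi_-)[x,t]e^{\phi_+\sigma_3/\e}$, this proves the jump relation.

For $\tau>0$ we have $\int|w|\le C\e\tau^{-3/2}$. By \eqref{Gron}, $|\cW-1|\le C\e\tau^{-3/2}$ if $\tau\ge\tau_0:=C\e^{2/3}$. Trivially $|\cW|\le e^{C/\e}$. Apply the maximum principle to $\cW\exp(-\cosh\frac{z-\sigma_0}{4\tau_0})$ in a rectangle of height $\tau_0$, for each $|\sigma_0|\le6r$. It shows that $\cW$ is bounded for $0\le\tau\le\tau_0$, $|z|\le6r$. So $|\cW-1|\le C\e\tau^{-3/2}$ in the whole half disc $|z|\le6r$. The maximum principle for $(z^2-36r^2)^2(\cW-1)$ now gives $\cW=1+O(\e)$ for $|z|\le5r$.

Let $|z|\ge r/2$ and $\tau\ge\eta$. On one of the intervals $[0,\pm y_0]$ we have $|z-q|\ge r/2$, so one of $\ft_\pm$ is $1+O(\e)$ by \eqref{Gron}. By \eqref{W} and \eqref{mloc}, so is the other. We conclude with \eqref{match}.
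\end{proof}

\subsection{The parametrices}
Put $\zeta=z/\delta=\sigma'+i\tau'$, $\langle z\rangle=\delta+|z|$, and $\mathsf N=\mat11{-1}1$.

\subsubsection*{RH problem for $\Psi$}
\begin{itemize}
\item[(a)] $\Psi$ is analytic off the real line and the rays $\arg\zeta=\pm\frac{2n}{2n+1}\pi$, all oriented from left to right. It is bounded near $0$.
\item[(b)] The jump matrices are $\mat1{-i}01$ on $\mathbb R^+$, $\mat10i1$ on the rays, and $-i\sigma_1$ on $\mathbb R^-$.
\item[(c)] $\Psi\sim\mathsf A(\zeta)\zeta^{-\sigma_3/4}\mathsf Ne^{-\zeta^{1/2}H_0\sigma_3}$ as $\zeta\to\infty$, where $\mathsf A=I+\mathsf A_1\zeta^{-1}+\cdots$.
\end{itemize}
Up to constant diagonal factors and a scaling of $\zeta$, this is the problem studied in Section 2 of \cite{CV} and of \cite{Cl}. It is shown there that it is solvable for all real $X,T$, with analytic dependence on $X,T$ and locally uniform asymptotics, and that
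\begin{equation}\label{U}
U=2\mathsf A_{1,11}-\mathsf A_{1,12}^2
\end{equation}
is a real pole-free solution of the rescaled ${\rm P_I^{n-1}}$ equation. The expansion in (c) is complete because the jumps of $\Psi e^{\zeta^{1/2}H_0\sigma_3}\mathsf N^{-1}\zeta^{\sigma_3/4}$ tend to $I$ faster than any power.

Let $\Psi^o$ be the continuation of $\Psi$ to the two half planes from the sectors adjacent to $\mathbb R^-$. Let $\Psi^c$ be the continuation from the other two sectors. Then $\Psi^c=\Psi^o\mat10{\pm i}1$ for $\pm\tau'>0$, and $\Psi^c$ has the jump $\mat1{-i}01$ on all of $\mathbb R$.

Taylor's formula for $F$ gives, on $I_0$,
\begin{align*}
&\phi/\e=\Theta+\zeta^{1/2}\rho(\zeta),\qquad \Theta=\zeta^{1/2}(H_0+\Delta),\qquad\Delta=\sum_{i=1}^{J-1}\delta^iH_i,\\
&|\rho^{(l)}(\zeta)|\le\delta^{J-1}\omega(\langle z\rangle)(1+|\zeta|)^{n+J-1-l},\qquad l=0,1,2 .
\end{align*}
Here $\omega$ is nondecreasing with $\omega(0+)=0$. Both $\Delta$ and $\rho$ vanish to second order at $0$.

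We first account for $\Delta$ by dressing. Treat its coefficients $s_l$ as formal variables, and let $\Sigma=\mat01\zeta0$. Removing polynomial parts order by order, we find a unique formal series $\mathcal T=I+\cdots$ in the $s_l$, with coefficients polynomial in $\zeta$, such that
\[
\hat{\mathsf A}:=\mathcal T\mathsf Ae^{-\Delta\Sigma}=I+\hat{\mathsf A}_1\zeta^{-1}+\cdots .
\]
Then $\hat\Psi=\mathcal T\Psi\sim\hat{\mathsf A}\zeta^{-\sigma_3/4}\mathsf Ne^{-\Theta\sigma_3}$ has constant jumps.

As usual \cite{SW}, $\hat\Psi_X\hat\Psi^{-1}$ and $\hat\Psi_{s_l}\hat\Psi^{-1}$ are the polynomial parts of $\hat{\mathsf A}\Sigma\hat{\mathsf A}^{-1}$ and $\zeta^l\hat{\mathsf A}\Sigma\hat{\mathsf A}^{-1}$. The first row of $\hat\Psi$ therefore solves $\psi_{XX}+\hat V\psi=\zeta\psi$ with $\hat V=4\hat{\mathsf A}_{1,11}-2\hat{\mathsf A}_{1,12}^2$. It also solves $\psi_{s_l}=\mathcal P\psi_X-\frac12\mathcal P_X\psi$, where $\mathcal P$ is the polynomial part of
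\[
\zeta^{l+1/2}\hat\Psi_{11}\hat\Psi_{12}\sim2\zeta^l\sum_{j\ge0}(4\zeta)^{-j}\mathcal L_{j-1}[\hat V].
\]
Compatibility gives $\partial_{s_l}\hat V=D_l\hat V$. With the actual values of the $s_l$, this yields
\begin{equation}\label{dress}
4\hat{\mathsf A}_{1,11}-2\hat{\mathsf A}_{1,12}^2=\sum_{i<J}\delta^iV_i\pmod{\delta^J}.
\end{equation}

Let $\Phi^o$ and $\Phi^c$ be the series $\mathcal T\Psi^oe^{\Theta\sigma_3}$ and $\mathcal T\Psi^ce^{\Theta\sigma_3}$ in $\delta$, truncated modulo $\delta^J$. From now on $\hat{\mathsf A}$ is truncated too. The relation $\Phi^o_+=-i\Phi^o_-\sigma_1$ on $\mathbb R^-$ is exact.

Fix a large $L$ and a smooth cutoff $\chi$ that equals $1$ on $[-1,1]$ and is supported in $(-2,2)$. Let $\Upsilon$ be $\chi(\tau')$ times a smooth function of $\sigma'$ that equals $1$ for $\sigma'\le-L-1$ and $0$ for $\sigma'\ge-L$. Define
\begin{align*}
&P^{(\infty)}=\delta^{-\sigma_3/4}\big[(1-\Upsilon)\Phi^c+\Upsilon\Phi^o\big],&&|z|\ge r/2,\\
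&\tilde P=\delta^{-\sigma_3/4}\Big[(1-\Upsilon)\Phi^c+\Upsilon\Phi^o\mat10{\pm i\mathcal E}1\Big],&&z\in\cU_0,\ \pm\tau>0,
\end{align*}
where
\[
\mathcal E=\exp\Big(2\Theta+2\zeta^{1/2}\big(\rho(\sigma')+i\tau'\rho'(\sigma')\big)\Big).
\]
Put $\Xi=\tilde P_+^{-1}\tilde P_-v_\phi-I$ on $I_0$. The local parametrix is $P=\tilde P\,(I+\chi(\tau')\Xi(\sigma'))$ for $\tau>0$, and $P=\tilde P$ for $\tau<0$.

\begin{lemma}\label{lempar}
\begin{itemize}
\item[(i)] $\langle z\rangle^{\sigma_3/4}P$, $\langle z\rangle^{\sigma_3/4}P^{(\infty)}$ and their inverses are bounded, and
\[
P^{(\infty)}=\delta^{-\sigma_3/4}\big(I+\hat{\mathsf A}_1\zeta^{-1}+O(\zeta^{-2})\big)\zeta^{-\sigma_3/4}\mathsf N .
\]
\item[(ii)] $P$ has the jump $v_\phi$. The jump of $P^{(\infty)}$ is $-i\sigma_1$ for $z<0$ and $I+O(e^{-|\zeta|})$ for $z>0$.
\item[(iii)] $P=P^{(\infty)}(I+O(\e))$ for $|z|\ge r/2$, $|\tau|\ge\eta$.
\item[(iv)] There is a function $b(\zeta)$, supported in $|\tau'|\le2$, with $\|b\|_{L^1}=o(\delta^{J-1})$ and $\|b\|_\infty=o(1)$. It bounds $|P^{-1}\db_\zeta P|$ and $|(P^{(\infty)})^{-1}\db_\zeta P^{(\infty)}|$ at all non-real points $\zeta+v$ with $-1\le v\le1$.
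\end{itemize}
\end{lemma}
\begin{proof}
The coefficients of $\Phi^c-\Phi^o$ are bounded by polynomials in $|\zeta|$ times $|e^{2\zeta^{1/2}H_0}|$. Near $\mathbb R^-$ and for $|\tau'|\ge1$, this is $O(e^{-c|\zeta|^{n-1/2}})$. Together with (c) and the jumps of $\Psi$, this gives all claims about $P^{(\infty)}$.

Since $n$ is odd, for $L$ large and $r$ small we have
\[
|e^{2\Theta}|+|\mathcal E|\le 2\exp(-c|\tau'||\sigma'|^{n-1/2})\qquad\text{on the support of $\Upsilon$ in $\cU_0$.}
\]
Therefore, by Taylor's formula in $\delta$ and the bound on $\rho$, the two matrices interpolated in $\tilde P$ differ by $o(\delta^{J-1})e^{-|\zeta|}$ on the support of $\nabla\Upsilon$.

On the real axis $\mathcal E_\pm=e^{2\phi_\pm/\e}$. Multiplying out the lens factors shows that $\Xi=0$ for $\sigma'\le-L-1$. Elsewhere, the jump of $\tilde P$ agrees with $v_\phi$ up to the truncation error and the terms containing $\rho$. Hence $|\Xi|+|\Xi'|=o(\delta^{J-1})e^{-|\sigma'|}$. At $0$ the derivative is bounded, because each error term contains a factor $\zeta^{1/2}H_i$, $i\ge1$, or $\zeta^{1/2}\rho$. This gives (i) and (ii). Part (iii) follows since $\mathcal E=O(e^{-c\eta/\e})$ there.

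It remains to estimate $\db_\zeta\mathcal E=i\tau'\zeta^{1/2}\rho''(\sigma')\mathcal E$. It is at most
\[
C\delta^{J-1}\omega(\langle z\rangle)\,|\tau'|\,|\sigma'|^{n+J-5/2}\exp(-c|\tau'||\sigma'|^{n-1/2}).
\]
A real shift of size at most $1$ only changes constants, including one in the argument of $\omega$. The supremum over $\tau'$ is at most $C\omega(\langle z\rangle)/|\sigma'|=o(1)$. The integral over $\tau'$ is at most $C\delta^{J-1}\omega(\langle z\rangle)|\sigma'|^{J-n-3/2}$. Since $J\le n$, dominated convergence proves (iv).
\end{proof}

\subsection{Final transformation $Y\mapsto R$}
Put
\[
R^{(0)}=Y^{(0)}P^{-1},\qquad R^{(j)}=Y^{(j)}(P^{(\infty)})^{-1}\ \ (j\ne0),\qquad R^{\rm out}=Y(P^{(\infty)})^{-1}.
\]
Take a smooth partition of unity $\varphi_j(\sigma)$ subordinate to the $I_j$. Let $\chi_0=\varphi_0\chi(\tau/r)$, and $\chi_j=\varphi_j\chi(\tau/\eta)$ for $j\ne0$. Define
\[
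R=\sum_j\chi_jR^{(j)}+\Big(1-\sum_j\chi_j\Big)R^{\rm out}.
\]
For fixed $\e$, $R$ is bounded and tends to $(1,0)$ at infinity.

For row vectors we use the norm $|R|_z=|R_1|+\langle z\rangle^{1/2}|R_2|$. By Lemma \ref{lempar}(i), it is comparable to $\langle z\rangle^{1/4}|RP|$, and likewise with $P^{(\infty)}$. Let
\[
\cN=\sup_{|\tau|\ge\eta}|R|_z .
\]
This is finite for each $\e$. For $|\tau|\ge\eta$, the pieces of $R$ agree up to relative errors $o(1)$ where their domains overlap, so each has norm at most $2\cN$. The next lemma replaces small norm theory.

\begin{lemma}\label{lemapriori}
For $\sigma_0$ in a fixed neighborhood of ${\rm supp}\,\varphi_j$ and $|\tau|\le\eta$, including both boundary values at $\tau=0$,
\[
\int_{|\sigma-\sigma_0|<\eta}|R^{(j)}|_z^2\,d\sigma\le C\eta\,\cN^2 .
\]
Moreover $|R^{(j)}|_z\le C\cN$ on the support of $\chi_j$ when $|\tau|\ge\eta/2$.
\end{lemma}
\begin{proof}
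For a row vector function $Q$, put $\|Q\|_\tau^2=\int\langle\sigma\rangle^{-1/2}|Q(\sigma+i\tau)|_\sigma^2d\sigma$. The weights $\langle\sigma\rangle^{\pm1/2}$ satisfy the Muckenhoupt $A_2$ condition uniformly in $\delta$. So the Cauchy transform between horizontal lines is uniformly bounded in these norms. If $Q$ is supported in $|\tau|<2\eta$ and decays rapidly, the Cauchy-Pompeiu formula gives
\begin{equation}\label{CP}
\sup_\tau\|Q\|_\tau\le C\|Q_+-Q_-\|_0+C\int\|\db Q\|_\tau\,d\tau ,
\end{equation}
where $\db$ is taken off the real axis.

We apply this to $Q=g\,\tilde\varphi(\sigma)\chi(\tau/\eta)R^{(j)}$, with $g=\exp(-\cosh\frac{z-\sigma_0}{4\eta})$. The cutoff $\tilde\varphi$ is supported in $I_j$ and equals $1$ within a fixed distance of the points $\sigma_0$ considered. It suffices to bound the left side of \eqref{CP} by $C\cN_0$, where $\cN_0=\eta^{1/2}\langle\sigma_0\rangle^{-1/4}\cN$. We go through the terms on the right.

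The term with $\chi'$ lies in $|\tau|\ge\eta$ and is $O(\cN_0)$.

On the support of $\tilde\varphi'$, which is bounded, we have
\[
|Y^{(j)}|\le e^{C/\e}|\tau|^{-1/2}\cN .
\]
This follows from \eqref{crudeE} and a bound for the Cauchy data at $0$. For bands, that bound is Lemma \ref{lemband}(iv). For $j=+\infty$, the $m_\pm$ are bounded because $\sigma-q\ge1$. In the other cases Gronwall's inequality suffices. Since $|g|\le\exp(-e^{c(1+|\sigma_0|)/\eta})$ there, this term is negligible.

By Lemma \ref{lempar}(iv), the term coming from the $\db$-derivative of the parametrix is $o(\eta/\delta)\sup_\tau\|Q\|_\tau$. For $j=0$ and for gaps, the jump term is $o(1)\sup_\tau\|Q\|_\tau$. These terms are absorbed in the left side.

For a band, the jump term is at most $C\|g\tilde\varphi Y_+^{(j)}\|_{L^2}$, and we use \eqref{pos}. Write $\mathcal G=Y_1^{(j)}Y_2^{(j)}/\ft$. On $\tau=\eta$ we have $|\mathcal G|\le C\langle z\rangle^{-1/2}\cN^2$.

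If $I_j$ is bounded, we deform $\int_{I_j}g^2\mathcal G\,d\sigma$ to the line $\tau=\eta$. On the vertical sides, $|\mathcal G|=|\ft\psi_+[x,t]\,\psi_-[x,t]|\le e^{C/\e}\tau^{-1/2}\cN^2$, so they are negligible. This gives $\int g^2|Y_+^{(j)}|^2\le C\cN_0^2$.

If $j=-\infty$, then $\mathcal G=2/(m_--m_+)$, where the Weyl functions are now those of $u(\cdot,t)$ at $x$. So $-\Im\mathcal G$ is positive and harmonic in the upper half plane. Its Poisson representation at $\sigma_0+i\eta$ gives the same bound.

This proves the first claim. The second follows from the mean value property of $Y^{(j)}$.
\end{proof}

\section{Proof of the results}
\subsection{Proof of Theorem \ref{thm1}}
Let $\mu=\db R$ in the sense of distributions. It includes the density $\frac i2(R_+-R_-)$ on the real axis. Let $\nu$ be the positive measure $|\mu|_z$, and $\|\nu\|$ its mass. We claim that
\begin{equation}\label{nu}
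\|\nu\|=o(d)\,\cN,\qquad \sup_{|\Im z|\ge\eta}\int\frac{\nu(dz')}{|z-z'|}=o(1)\,\cN .
\end{equation}
We call the second quantity the potential. There are five contributions, and in each we use Lemma \ref{lemapriori} on horizontal segments of length $\eta$.
\begin{enumerate}
\item The jump on a band is $Y_-^{(j)}(S\sigma_1-I)(P_-^{(\infty)})^{-1}$, of norm at most $Ce\,|R_-^{(j)}|_z$. By Cauchy-Schwarz and \eqref{eblock}, its mass is at most $C\cN\sum_KKe_K=o(d)\cN$. Its potential is at most $C\cN\eta^{-1/2}\|e\|_{L^2}=o(1)\cN$.
\item The jump on $I_0$ has norm $O(\e)|R^{(0)}_-|_z$. Its mass is $O(\e)\cN$, and its potential is $O(\e\log\frac1\eta)\cN$. The jumps on gaps are exponentially small.
\item The $\db$-derivatives of the parametrices give mass $C\cN\delta\|b\|_{L^1}=o(d)\cN$. Their potential is $C\cN(\|b\|_{L^1}+\|b\|_\infty)=o(1)\cN$.
\item For $|\tau|<\eta$, the cutoffs contribute $\frac12\sum_j\varphi_j'R^{(j)}$, which has bounded support. The mass is $O(\eta)\cN$, and the potential is $O(\eta\log\frac1\eta)\cN$.
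\item For $|\tau|>\eta$, the cutoffs contribute $\sum_j(\db\chi_j)(R^{(j)}-R^{\rm out})$, which vanishes for $|z|<r$. The term $j=0$ is $O(\e)\cN$ on a bounded set. The other terms are $O(e/\eta)\cN$ on $\eta<|\tau|<2\eta$. They have mass $o(d)\cN$, and potential at most $C\cN(\sup e+\eta^{-1/2}o(d))=o(1)\cN$.
\end{enumerate}
This proves \eqref{nu}.

By Liouville's theorem,
\[
R(z)=(1,0)+\frac1\pi\int\frac{\mu(dz')}{z-z'} .
\]
We have
\[
\frac{\langle z\rangle^{1/2}}{\langle z'\rangle^{1/2}|z-z'|}\le\frac2{|z-z'|}+\frac1{\langle z'\rangle}.
\]
Hence, for $|\tau|\ge\eta$,
\begin{equation}\label{close}
|R(z)-(1,0)|_z\le C\int\Big(\frac1{|z-z'|}+\frac1{\langle z'\rangle}\Big)\nu(dz')=o(1)\,\cN ,
\end{equation}
where we used $d\le C\delta$. Since $\cN$ is finite, this implies $\cN\le2$ for small $\e$.

The measure $\mu$ is supported in a horizontal strip. So $R=(1,0)+M/z+o(1/z)$ as $z\to i\infty$, with
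\[
M=\frac1\pi\int\mu,\qquad M_1=o(d),\qquad M_2=o(d\,\delta^{-1/2}).
\]
Substituting $Y=RP^{(\infty)}$ in \eqref{rec}, we obtain
\begin{equation}\label{final}
u(x,t,\e)-u_c=4\big(\delta\hat{\mathsf A}_{1,11}+M_1\big)-2\big(\delta^{1/2}\hat{\mathsf A}_{1,12}+M_2\big)^2 .
\end{equation}
By \eqref{dress}, this is \eqref{main}. \qed

\subsection{Proof of Theorem \ref{thm2}}
The first assertion is contained in Remark \ref{later}. The coefficients $V_i$ do not depend on $W$. For each $l\in\mathbb N$, consider the set of $W$ for which the normalized error in the theorem exceeds $l$ for some $\e<1/l$. It is open, by continuity of the flow. By Baire's theorem, it suffices to prove that it is dense.

Take $W\in C_c^\infty(\mathbb R\setminus\mathcal I)$ in the ball, and rename $u_0+W$ as $u_0$. For each $\mathcal A>0$ we construct $W_\e\in C_c^\infty(\mathbb R\setminus\mathcal I)$, tending to $0$ in $H^{s'}$, such that the error in \eqref{main} at $(x_c,t_c)$ for the data $u_0+W_\e$ is $(c_0\mathcal A+o(1))d$. The constant $c_0>0$ will not depend on $\mathcal A$, so this proves density.

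\subsubsection*{The perturbation}
Fix the covering of Section \ref{phases} for $u_0$, with $Z\ge4\sup|q|+8$. On $I_{-\infty}$ write $\lb=-\kappa^2$ with $\kappa>0$, and put
\[
\Omega(\kappa)=-i\theta_+-\int_0^\infty\big(\sqrt{\kappa^2+u_0}-\kappa\big)dy .
\]
This has a differentiable expansion at infinity with leading term $4^mt_c\kappa^{2m+1}$. We can therefore choose a compact interval $\mathcal K$ of large $\kappa$ on which $\Omega''>0$ and $\varphi_{-\infty}=1$. We can also arrange that $\mathcal Y=\Omega'(\mathcal K)$ lies at distance at least $1$ to the right of $\mathcal I$, of ${\rm supp}\,u_0$, and of all finite $y^+$.

Let $\Omega^*$ be the Legendre transform of $\Omega$, defined on $\mathcal Y$. Let $\varphi\ge0$ be smooth, nonzero, and supported in the interior of $\mathcal Y$. Set
\[
W_\e(y)=\mathcal A\,\e^s\varphi(y)\cos\Big(\frac{2\Omega^*(y)}\e-\frac\pi4\Big).
\]
These functions are bounded in $H^s$ and tend to $0$ in $H^{s'}$.

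The estimates for bounded $I_j$ are not affected by $W_\e$. For $j=-\infty$ they hold with $e_K=CdK^{-s-1/2}$. Thus $\nu$ has mass $o(d)\cN$, apart from a part of mass $O(d)\cN$ in $\cU_{-\infty}$. The bound \eqref{close} still holds. It follows that $\cN\le2$ and $M_2=O(d)+o(d\,\delta^{-1/2})$. By \eqref{final}, the error in \eqref{main} is $4M_1+o(d)$.

Only contributions 1 and 5, for $j=-\infty$, can be of order $d$. The blocks with $K\ge K_1$ contribute $O(dK_1^{1/2-s})$, and $K_1$ is arbitrary. So we may restrict to bounded $z$.

There, contribution 5 is $o(d)$. Indeed, $\varrho_\pm=O(\e)$ by \eqref{mloc}. The left side of \eqref{norm} is $O(d^2+\e)$, because the only finite endpoint is $0$. Finally, by \eqref{harm}, the function $1-\hat\ft+Cd^2$ is bounded and has positive real part in $\mathcal Q$. Its power $\frac34$ has modulus comparable to its real part, and is $O(d^{3/2})$ at the center. Hence $1-\hat\ft$ has $L^1$ norm $O(d^{3/2})$ on horizontal lines over the block.

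\subsubsection*{The reflection coefficient}
Let $\tau=0$, and use the splitting $q_1=u_0-u_c$, $q_2=W_\e$. Define $A,B$ with $p$ in place of $p_*$. This changes the phases by $O(\e^s+d^2)=o(d)$. Then
\[
\binom AB'=\Gamma'\binom AB,\qquad \Gamma'=w\mat1{e^{-2\int_0^yp/\e}}{-e^{2\int_0^yp/\e}}{-1}.
\]
On $\mathcal Y$ we have $w=-W_\e/(2i\e\kappa)$ and $\int_0^yp-\theta_+=i(\kappa y-\Omega(\kappa))$. Outside $\mathcal Y$, $\int|w|=O(\e)$.

Let $y_\kappa\in\mathcal Y$ minimize $|(\Omega^*)'-\kappa|$. Divide $\mathcal Y$ into the piece $|y-y_\kappa|\le\sqrt\e$ and $O(\log\frac1\e)$ intervals on which $|y-y_\kappa|\asymp2^l\sqrt\e$. On such an interval, $\Gamma$ has total variation $O(2^ld)$. By integration by parts, it has oscillation $O(2^{-l}d)$. On the central piece, both are $O(d)$.

Normalize $\Gamma$ to vanish at the start of an interval, and write the transfer matrix as $(I+\Gamma)\mathcal M$. Then $(I+\Gamma)\mathcal M'=\Gamma'\Gamma\mathcal M$, so $\mathcal M=I+O(d^2)$. Multiplying over the intervals, the total transfer matrix is $I+\int\Gamma'+O(\e+d^2\log\frac1\e)$. The method of stationary phase now gives $\ft=1+o(d)$ and
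\begin{align*}
\fr_+e^{2\theta_+/\e}&=\frac1{2i\e\kappa}\int W_\e(y)\,e^{-2i(\kappa y-\Omega(\kappa))/\e}dy+o(d)\\
&=\frac{\mathcal Ad}{4i\kappa}\sqrt{\pi\Omega''(\kappa)}\,\varphi(\Omega'(\kappa))+o(d).
\end{align*}
This holds uniformly for bounded $z$, with the main term read as $0$ for $\kappa\notin\mathcal K$.

\subsubsection*{Conclusion}
Apply \eqref{CP} to $R^{(-\infty)}-(1,0)$, multiplied by $\chi(\tau/\eta)$ and by a compactly supported cutoff in $\sigma$. The jump is $O(d)$ in $L^2$, and \eqref{close} controls the region $|\tau|\ge\eta$. The remaining terms are $o(1)$ by Lemma \ref{lemapriori}. Hence $R_-^{(-\infty)}\to(1,0)$ locally in $L^2$. Also $P^{(\infty)}=(I+o(1))z^{-\sigma_3/4}\mathsf N$ on $I_{-\infty}$.

By \eqref{S}, the first component of $R_+^{(-\infty)}-R_-^{(-\infty)}$ therefore equals
\[
\tfrac12(1,1)(S\sigma_1-I)(1,1)^T=i\,\Im\big(\fr_+e^{2\theta_+/\e}\big)
\]
up to errors that are $o(d)$ locally in $L^1$. Since $|d\sigma|=2\kappa\,d\kappa$, we arrive at
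\[
4M_1=\frac{\mathcal Ad}{\sqrt\pi}\int_{\mathcal K}\sqrt{\Omega''(\kappa)}\,\varphi(\Omega'(\kappa))\,d\kappa+o(d).
\]
The integral is positive and does not depend on $\mathcal A$. This completes the proof. \qed

\end{document}
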